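\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\U}{\mathscr U}
\newcommand{\E}{\mathscr E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\K}{\mathfrak K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{Geometric control of waves in polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

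\begin{abstract}
We prove that the wave equation in an arbitrary plane polygon is observable in time $T$ through a continuous function $b$ if and only if the integral of $b^2$ is bounded from below on the billiard trajectories of length $T$ that miss the vertices. The rays diffracted by the corners need not be observed, and nothing is assumed about the angles or about alignments of vertices. We also find the optimal time for boundary observation.

As applications, we characterize the continuous dampings that produce exponential decay, and we prove the nontrapping resolvent estimate outside every nontrapping polygonal obstacle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
By a \emph{polygon} we mean a bounded connected open set $\Omega\subset\R^2$ whose boundary is a finite union of disjoint simple closed polygonal lines. It need not be convex or simply connected. Let $\Delta$ be the Dirichlet or the Neumann Laplacian in $\Omega$, let $H^s$ be the scale of spaces defined by $(1-\Delta)^{s/2}$, and let $b\in C^0(\overline\Omega;\R)$. The control problem is to steer the solution of
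\begin{equation}\label{e:control}
\dd_t^2u-\Delta u=bf
\end{equation}
between any two states of $H^1\times L^2$ in time $T$, with $f\in L^2((0,T)\times\Omega)$. By duality, this is possible exactly when the solutions of
\begin{equation}\label{e:wave}
\dd_t^2v-\Delta v=0,\qquad (v,\dd_tv)|_{t=0}=(v_0,v_1)
\end{equation}
satisfy the observability inequality
\begin{equation}\label{e:obs}
\E_0(v)\le \mathfrak C_{obs}\int_0^T\|bv(t)\|_{L^2}^2\,dt,
\qquad\text{where }\ \E_s(v)=\tfrac12\big(\|v_0\|_{H^s}^2+\|v_1\|_{H^{s-1}}^2\big).
\end{equation}

In smooth geometries the answer is the Geometric Control Condition (GCC) of Rauch--Taylor and Bardos--Lebeau--Rauch \cite{RT74,BLR92,BG97}: all rays of length $T$ must be observed. On a closed manifold, Laurent and L\'eautaud \cite{LL16} made this quantitative. They bound the observability constant from below and from above in terms of
\[
\K(T)=\inf_\gamma\int_0^Tb^2(\gamma(t))\,dt ,
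\]
where $\gamma$ runs over unit speed geodesics. This quantity appears because, by Egorov's theorem, the Gramian is a pseudodifferential operator whose symbol is the integral above \cite{DL09}. It is natural to ask whether the positivity of $\K(T)$ remains the criterion when Egorov's theorem fails. The theory has been extended to $C^1$ metrics and $C^2$ boundaries \cite{BDLR}. On the other hand, GCC is no longer sufficient in the presence of time-dependent potentials \cite{LLZ26}.

Corners are the most familiar obstruction to geometric optics. Multipliers still apply in polygons \cite{Lio88,Gri89}, under their usual restrictive hypotheses. Burq \cite{Bur98} extended the microlocal approach to plane domains with corners and obtained sufficient conditions involving the rays that meet the corners. To our knowledge, no necessary and sufficient condition was known for general polygons. For eigenfunctions, observability from a neighborhood of all the vertices is studied in \cite{HHM09,CGM20}.

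The difficulty is that a singularity which hits a vertex may leave it in any direction \cite{CT82,MW04,Vas08}. Thus any unobserved side or diagonal carries a trapped diffracted ray, which bounces between its two ends. Diffracted waves are often smoother than the incident wave \cite{MW04}, but this gain is lost in two situations.
\begin{enumerate}
\item If the incident wave focuses on the vertex, a fixed part of its energy may be scattered in all directions.
\item If a ray passes through several vertices, a beam along it is cut at each of them. Part of the energy then follows zigzag paths which no billiard trajectory approximates. Such repeated diffractions are studied in \cite{BPS00,FHH18}, and long chains of them are excluded by hypothesis in \cite{BW13}.
\end{enumerate}
Both effects are of order one in the energy norm. We prove that neither can hide a wave from an observer who sees the ordinary billiard trajectories.

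\subsection{Main results}
A billiard trajectory in $\Omega$, travelled at unit speed, is \emph{regular} if it meets no vertex and does not run along a side. We set
\begin{equation}\label{e:K}
\K(T)=\inf\Big\{\int_0^Tb^2(\gamma(t))\,dt\ :\ \gamma\text{ regular on }[0,T]\Big\}.
\end{equation}

\begin{theorem}[Internal observation]\label{t:int}
Let $\Omega$ be a polygon with Dirichlet or Neumann conditions, $b\in C^0(\overline\Omega;\R)$ and $T>0$. Then \eqref{e:obs} holds for some $\mathfrak C_{obs}$ if and only if $\K(T)>0$.
\end{theorem}

We actually prove this on every compact oriented flat surface with conical points. This includes the boundary of a convex polyhedron and all translation surfaces.

For example, let $\Omega$ be a regular pentagon of side $L$, and let $b$ vanish exactly on one closed side. Lemma~\ref{l:geom} shows that $\K(T)>0$ if and only if $T>L$. For such $T$ the condition persists under small uniform perturbations of $b$, so $b$ may vanish in a whole neighborhood of that side. The equation is then observable, although a diffracted ray stays forever in the region where $b=0$.

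Duality and Haraux's lemma \cite{Har89} give the following consequence.

\begin{corollary}[Control and stabilization]
Equation \eqref{e:control} is exactly controllable in time $T$ if and only if $\K(T)>0$. With Dirichlet conditions, the energy of the solutions of $\dd_t^2v-\Delta v+b^2\dd_tv=0$ decays at a uniform exponential rate if and only if $\K(T)>0$ for some $T$.
\end{corollary}

We turn to boundary observation. Let $b\in C^0(\dd\Omega;\R)$ vanish near the vertices, and set
\[
\K_\dd(T)=\inf_{\gamma\text{ regular}}\ \sum_t b^2(\gamma(t))\cos\vartheta(t).
\]
The sum is over the reflection times $t\in[0,T]$, and $\vartheta(t)$ is the angle between $\gamma$ and the normal.

\begin{theorem}[Boundary observation]\label{t:bdry}
Consider Dirichlet conditions and the inequality
\begin{equation}\label{e:obsb}
\E_1(v)\le \mathfrak C_{obs}\int_0^T\|b\,\dd_\nu v(t)\|^2_{L^2(\dd\Omega)}\,dt .
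\end{equation}
If it holds, then $\K_\dd(T)>0$. Conversely, it holds as soon as $\K_\dd(T_0)>0$ for some $T_0<T$.
\end{theorem}

Our last statement concerns scattering. Consider an obstacle made of finitely many disjoint closed polygons, with connected exterior. Call it \emph{nontrapping} if, for each $R$, the regular exterior trajectories that start in $B(0,R)$ leave this ball in a uniformly bounded time.

\begin{corollary}[Resolvent estimate]\label{c:res}
Outside a nontrapping polygonal obstacle, with Dirichlet or Neumann conditions, the outgoing resolvent satisfies, for every $\chi\in C_c^\infty(\R^2)$ and all large $\lambda$,
\[
\|\chi(\Delta+\lambda^2+i0)^{-1}\chi\|_{L^2\to L^2}\le C\lambda^{-1}.
\]
\end{corollary}

Baskin and Wunsch \cite{BW13} proved this bound under an additional hypothesis which excludes alignments of three vertices. Under that hypothesis they also obtain a logarithmic resonance-free region, which we do not address.

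In contrast with \cite{LL16}, our proofs are by contradiction and give no upper bound for $\mathfrak C_{obs}$. They use both the dimension two and the straightness of the sides.

\subsection{Idea of the proof and plan of the article}
The main point is Theorem~\ref{t:prop}: if a high-frequency wave avoids an open set during a time interval, then so does some limit of regular trajectories. This is not a propagation theorem in the usual sense. Energy does travel along other paths, and we only claim that it cannot travel along those paths alone.

We double $\Omega$ into a flat surface with conical points. At a vertex, the outgoing profile is obtained from the incoming one by the operator $e^{-i\pi|D_\theta|}$ of Cheeger and Taylor \cite{CT82}. We separate bounded from unbounded angular momenta, in the spirit of two-microlocal measures \cite{FK00}. Burq and G\'erard \cite{BG20} used such a second microlocalization for rays that graze a polygonal damping region.

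Bounded angular momenta correspond to situation (1), and we treat them with the F.~and M.~Riesz theorem. Situation (2) leads to a model problem. Each segment between two vertices carries a state of a one-dimensional free particle, and each vertex exchanges half-lines between these states. The limits of regular trajectories are the itineraries that change side at most once. We prove that the support of every nonzero solution of the model contains such an itinerary.

Section~\ref{s:HF} contains this high-frequency analysis. In Section~\ref{s:full} we deduce the results stated above, removing the low frequencies as in \cite{BLR92}. Appendix~\ref{s:geom} describes the limits of regular trajectories.

\section{The high-frequency analysis}\label{s:HF}

\subsection{Preliminaries}
Gluing two copies of $\Omega$ along the boundary gives a compact connected oriented surface $X$, which is flat outside the finite set $V$ of vertices. Near a vertex of interior angle $\alpha/2$, it is isometric to the cone
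\[
C=(0,\infty)_r\times\Ss_\theta,\qquad \Ss=\R/\alpha\mathbb Z,\qquad\text{with metric } dr^2+r^2d\theta^2 .
\]
Let $\Delta$ be the Laplacian with form domain $H^1(X)$, and let $\iota$ exchange the two copies. On odd and even functions, $\Delta$ is the Dirichlet and the Neumann Laplacian of $\Omega$ respectively.

In this section $X$ is any compact connected oriented flat surface with conical points. We put $X_0=X\setminus V$, $\Lambda=\sqrt{-\Delta}$ and $U(t)=e^{-it\Lambda}$. We identify vectors and covectors, and write $SX_0$ for the unit tangent bundle and $\varphi_t$ for the geodesic flow. A geodesic is \emph{regular} if it stays in $X_0$. We fix $r_0>0$ such that the balls $B(p,5r_0)$, $p\in V$, are disjoint and conic.

\begin{definition}
A \emph{ray} is a unit speed curve which is geodesic in $X_0$ and has the following property. At each visit to a vertex, it arrives along a half-line of angle $\theta$ and leaves along the half-line of angle $\theta+\eps\pi$, where $\eps\in\{+,-\}$ is the \emph{sign} of the visit. A ray is \emph{admissible} if its signs can be chosen so that their sequence changes at most once.
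\end{definition}

By Lemma~\ref{l:geom}, the admissible rays on a compact time interval are the uniform limits of regular geodesics.

\medskip
Since beams interfere at the vertices, we need a version of semiclassical measures that retains phases. Fix $h=h_n\to0$ and a free ultrafilter $\U$ on $\mathbb N$. In this section all limits and symbols $o(1)$ are taken along $\U$. For a Hilbert space $H$, let $H^\U$ be the Hilbert space of bounded sequences in $H$ modulo those that are $o(1)$. Bounded sequences of operators act on $H^\U$. We use two general facts.

First, a $*$-representation of $C_0(Z)$ on a Hilbert space is given by a projection-valued measure $E$ on $Z$. The \emph{support} of a vector $g$ is that of the measure $\|E(\cdot)g\|^2$.

Second, for Hilbert spaces $H$ and $K$ we have an orthogonal decomposition
\begin{equation}\label{e:split}
(H\otimes K)^\U=(H\otimes K^\U)\oplus\mathcal N,
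\end{equation}
where the first summand is spanned by the sequences $e\otimes k_n$ with $e\in H$ fixed. Both summands are invariant under $B\otimes\Id$ for every bounded operator $B$ on $H$. If $B$ is compact, then $B\otimes\Id$ vanishes on $\mathcal N$, because its adjoint takes values in the first summand. We write $g=g_0+g_\infty$, and call $g_0$ the \emph{compact part} and $g_\infty$ the \emph{escaping part} of $g$.

\medskip
Let $Y$ be $X$, a cone or the plane, and let $Y_0$ be the complement of its vertices. Let $\Hc(Y)\subset L^2(Y)^\U$ consist of the classes of sequences $g_n\in D(\Delta)$ with
\[
(h^2\Delta+1)g_n=o(1)\quad\text{in }L^2 .
\]
A diagonal argument shows that this subspace is closed. Such sequences satisfy $h\Lambda g_n=g_n+o(1)$. The space $\Hc(Y)$ is preserved by $U(t)$, by smooth cutoffs that are constant near the vertices, and by the semiclassical operators $\Op_h(a)$, $a\in C_c^\infty(T^*Y_0)$, with compactly supported kernels. By the symbolic calculus \cite{Zwo12}, the last operators define a $*$-representation of $C_0(SY_0)$ on $\Hc(Y)$. We denote its projection-valued measure by $E$. All this is local, so vectors microlocalized in a chart can be transferred between $X$, a cone and the plane by local isometries.

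For $f\in\Hc(X)$ we put $u(t)=U(t)f$ and $\mu_t=\|E(\cdot)u(t)\|^2$.

\begin{theorem}\label{t:prop}
Let $f\in\Hc(X)$ be nonzero and let $\Oc\subset SX_0$ be open. Assume that $\mu_t(\Oc)=0$ for almost every $t\in(0,T)$. Then, for every $T'<T$, there is an admissible ray of length $T'$ whose velocity never belongs to $\Oc$.
\end{theorem}

The rest of the section is devoted to the proof. We compare propagators by means of the following remark. Let $g\in\Hc(Y)$, and let $w_n$ be defined on a possibly unbounded time interval $J\ni0$, with
\[
h\|\nabla(w_n(0)-g_n)\|+\|ih\dd_tw_n(0)-g_n\|+h\|(\dd_t^2-\Delta)w_n\|_{L^1(J;L^2)}=o(1).
\]
Then the energy inequality for $w_n-U(t)g_n$ gives
\begin{equation}\label{e:energy}
\sup_{t\in J}\|ih\dd_tw_n(t)-U(t)g_n\|=o(1).
\end{equation}
In particular $U(t)$ has finite speed of propagation on $\Hc(Y)$. If $g$ lives in $B(p,2r_0)$ and $|t|\le2r_0$, then $U(t)g$ may be computed on the cone.

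\begin{lemma}\label{l:flat}
Assume that the geodesic issued from $\rho\in SX_0$ is regular between the times $0$ and $t$, and develop it in the plane. If $A$ is a small neighborhood of $\rho$, then $U(t)=e^{-it|D|}$ on $\ran E(A)$ in the developed charts. Consequently
\[
U(t)E(A)=E(\varphi_tA)U(t)
\]
for every Borel set $A$ of vectors whose geodesics are regular between $0$ and $t$.
\end{lemma}

\begin{proof}
We may take $t$ small. For $g\in\ran E(A)$ we have $g=\Op_h(a)g$, where $a=1$ near $\overline A$. Apply \eqref{e:energy} to $w_n=\chi e^{-it|D|}\Op_h(a)g_n$, where $\chi=1$ near the lines issued from $\supp a$. The source term is $O(h^\infty)$ by nonstationary phase. This proves the first statement. It follows that $U(t)$ maps $\ran E(A)$ into $\ran E(\varphi_tA)$, first for small Borel sets $A$ and then in general by countable additivity. The same applies to $U(-t)$, and unitarity gives the identity.
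\end{proof}

\subsection{Scattering by a vertex}
On the cone $C$, write $g=\sum_\nu g_\nu(r)e^{i\nu\theta}$, with $\nu\in\frac{2\pi}\alpha\mathbb Z$, and set
\[
\F g(\lambda,\theta)=\lambda^{1/2}\sum_\nu e^{i\nu\theta}\int_0^\infty J_{|\nu|}(\lambda r)g_\nu(r)\,r\,dr,\qquad
\F_\pm=e^{\mp i\pi|D_\theta|/2}\F .
\]
These operators are unitary from $L^2(C)$ onto $L^2(\R_+\times\Ss,d\lambda\,d\theta)$ and turn $\Lambda$ into multiplication by $\lambda$; see \cite{CT82}. The large argument asymptotics of Bessel functions give, for each $g\in L^2(C)$,
\begin{equation}\label{e:asym}
\Big\|r^{1/2}U(t)g-\frac{e^{\mp i\pi/4}}{\sqrt{2\pi}}\int_0^\infty e^{i\lambda(\pm r-t)}\F_\pm g\,d\lambda\Big\|_{L^2(dr\,d\theta)}\longrightarrow0,\qquad t\to\pm\infty .
\end{equation}
(This is checked on a single mode with $\F g\in C_c^\infty$, and extends by density.) When $C$ is the plane and $e_\theta=(\cos\theta,\sin\theta)$, we have
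\begin{equation}\label{e:plane}
\F_\pm g(\lambda,\theta)=\lambda^{1/2}\,\hat g(\pm\lambda e_\theta),
\end{equation}
where $\hat g$ is the unitary Fourier transform. In general $\F_+=\mathsf S\F_-$, with
\begin{equation}\label{e:S}
\mathsf S=e^{-i\pi|D_\theta|}=\tau_{\pi}\Pi_++\tau_{-\pi}\Pi_- .
\end{equation}
Here $\Pi_+=1_{D_\theta\ge0}$, $\Pi_-=1_{D_\theta<0}$ and $\tau_aG(\theta)=G(\theta-a)$.

On $L^2(\R_\lambda\times\Ss)^\U$, the $C_0$ functions of the four operators $h\lambda$, $hD_\theta$, $i\dd_\lambda$ and $\theta$ commute, since the commutators are $O(h)$ for smooth compactly supported functions. Let $\Theta$ be the projection-valued measure of $\theta$. For an interval $I$, let $\G(I)$ be the joint spectral subspace
\[
\{h\lambda=1,\quad hD_\theta=0,\quad i\dd_\lambda\in I\}.
\]
For an interval $I\Subset(0,\infty)$ and a Borel set $J\subset\Ss$, let $R^\pm(I,J)$ be the set of the radial vectors $\pm\dd_r$ at the points $(r,\theta)\in I\times J$.

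\begin{lemma}\label{l:cone}
The operator $\F_\pm$ maps $\ran E(R^\pm(I,J))$ unitarily onto $\Theta(J)\G(\pm I)$. If $J$ lies in a short arc, and the corresponding sector is identified with a plane sector with vertex $0$, then \eqref{e:plane} holds on this range.
\end{lemma}

\begin{proof}
We treat the sign $+$; the other is symmetric. By additivity we may assume that $J$ lies in a short arc.

In the plane, $\F_+$ is the Fourier transform followed by a change to polar coordinates. It therefore takes microlocalization at $(x,e_\theta)$ to microlocalization at
\[
(h\lambda,\ \theta,\ i\dd_\lambda,\ ih\dd_\theta)=(1,\ \theta,\ x\cdot e_\theta,\ x\cdot e_\theta^\perp).
\]
This gives the first statement in the plane. The space $\Theta(J)\G(I)$ depends only on a neighborhood of $\overline J$ in the circle, so it remains to prove the second statement.

Let $g\in\ran E(R^+(I,J))$, and choose $a$ supported close to the closure of $R^+(I,J)$ with $g=\Op_h(a)g$. Let $\chi$ be supported in a slightly larger sector and away from the vertex. We take it homogeneous of degree $0$ for large $r$, and equal to $1$ on a neighborhood, conic at infinity, of the forward half-lines issued from $\supp a$. For $t\ge0$, nonstationary phase shows that the plane wave $e^{-it|D|}\Op_h(a)g_n$ is $O(h^\infty(1+t)^{-\infty})$ in $H^1(\{\chi\ne1\})$. Hence \eqref{e:energy} applies on $[0,\infty)$ to $w_n=\chi e^{-it|D|}\Op_h(a)g_n$. The evolutions of $g_n$ on the cone and in the plane thus agree up to $o(1)$, uniformly in $t\ge0$. Let $t\to+\infty$ for fixed $n$, and use \eqref{e:asym} on both spaces. The two transforms $\F_+g_n$ then agree up to $o(1)$.
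\end{proof}

Fix $\delta\in(0,r_0/2)$ and put $I_\delta=(r_0-\delta,r_0+\delta)$. Given a vertex $p$ and a time $t_0$, define
\begin{equation}\label{e:G}
g^\pm=E\big(R^\pm(I_\delta,\Ss)\big)u(t_0\pm r_0),\qquad G^\pm=e^{\pm ir_0\lambda}\F_\pm g^\pm .
\end{equation}
Thus $G^-$ and $G^+$ describe the part of $u$ that reaches $p$, and the part that leaves it, at a time within $\delta$ of $t_0$.

The operator $\mathsf S$ preserves each $\G(I)$, and $e^{-it\lambda}$ maps $\G(I)$ onto $\G(I+t)$. By Lemma~\ref{l:cone}, $U(2r_0)$ therefore maps $\ran E(R^-(I_\delta,\Ss))$ onto $\ran E(R^+(I_\delta,\Ss))$. Hence $g^+=U(2r_0)g^-$, that is,
\begin{equation}\label{e:scat}
G^+=\mathsf SG^- .
\end{equation}

We split $G^\pm=G^\pm_0+G^\pm_\infty$ by \eqref{e:split}, with $H=L^2(\Ss)$ and $K=L^2(\R_\lambda)$. Both parts satisfy \eqref{e:scat}, and the splitting commutes with $\Theta$. On compact parts, $\Theta(J)$ is multiplication by $1_J$, so $\Theta$ has no atoms there. On escaping parts, $\Pi_\pm$ commutes with $\Theta$, because $[\Pi_\pm,\phi(\theta)]$ is compact for continuous $\phi$. So \eqref{e:S} yields, for every Borel set $J$ and each sign $\eps$,
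\begin{equation}\label{e:geomscat}
\Pi_\eps\,\Theta(J+\eps\pi)\,G^+_\infty=\tau_{\eps\pi}\,\Pi_\eps\,\Theta(J)\,G^-_\infty .
\end{equation}

We also need to know that a wave cannot remain at the vertices.

\begin{lemma}\label{l:leave}
If $\mu_0=\mu_{r_0}=0$, then $f=0$.
\end{lemma}

\begin{proof}
Under this assumption $u(0)$ and $u(r_0)$ are annihilated by all cutoffs supported in $X_0$. By finite speed of propagation, we are reduced to a vector $g\in\Hc(C)$ such that both $g$ and $U(r_0)g$ have representatives supported in $\{r\le\eta\}$, for every $\eta>0$.

For such a representative of $g$, Bessel's equation shows that $F=\F g_n$ satisfies
\[
-\dd_\lambda^2F+\lambda^{-2}\big(D_\theta^2-\tfrac14\big)F=\F(r^2g_n).
\]
Take $\phi\in C_c^\infty(0,\infty)$ equal to $1$ near $1$, multiply by $\phi(h\lambda)^2\overline F$, and integrate. We get
\[
\|\dd_\lambda(\phi(h\lambda)F)\|^2\le(\eta^2+Ch^2)\|g_n\|^2 .
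\]
So $\F g$ lies in the spectral subspace $\{i\dd_\lambda=0\}$. The same is true of $\F U(r_0)g=e^{-ir_0\lambda}\F g$, which also lies in $\{i\dd_\lambda=r_0\}$. Hence $g=0$.
\end{proof}

\subsection{Beams joining the vertices}
A \emph{beam} $\beta$ is a maximal regular geodesic $\gamma_\beta:(t_-,t_+)\to X_0$, with its time parametrization, such that $t_-$ or $t_+$ is finite. Note that $t_+-t_-\ge5r_0$.

A beam ending at a vertex has two \emph{successors} $\beta^+$ and $\beta^-$, which continue it as a ray with the corresponding sign. They may coincide. Likewise, a beam starting at a vertex has one \emph{predecessor} of each sign.

Develop $\gamma_\beta$ in the plane, preserving orientation, so that $\gamma_\beta(t)=(t,0)$. For $t\in[t_-+r_0,t_+-r_0]$ set
\[
g_\beta(t)=E\big(\{\dot\gamma_\beta(t+s):|s|<\delta\}\big)u(t),\qquad
\Psi_\beta(\lambda,\phi)=\lambda^{1/2}e^{it\lambda}\,\widehat{g_\beta(t)}(\lambda e_\phi).
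\]
By Lemma~\ref{l:flat}, applied to short pieces of the segment, $\Psi_\beta$ does not depend on $t$. It is concentrated at $\phi=0$. We cut it off near this point and make the unitary change of variable
\[
\sigma=2\sqrt\lambda\,\sin(\phi/2),\qquad\text{so that}\qquad \lambda(1-\cos\phi)=\sigma^2/2 .
\]
This gives a vector $\psi_\beta\in(L^2(\R_\sigma)\otimes K)^\U$, where $K=L^2(\R_\lambda)$. On $L^2(\R_\sigma)$, define the projections
\[
P_\pm=1_{\pm D_\sigma>0},\qquad
Q_t^\pm=e^{it\sigma^2/2}P_\pm e^{-it\sigma^2/2}=1_{\pm(D_\sigma-t\sigma)>0}.
\]

\begin{lemma}\label{l:relation}
If the beam $\beta$ ends at time $t$, then
\begin{equation}\label{e:model}
Q_t^+\psi_{\beta^+}=Q_t^+\psi_\beta,\qquad Q_t^-\psi_{\beta^-}=Q_t^-\psi_\beta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta$ arrive at $p$ along the half-line of angle $\theta_0$, and consider \eqref{e:G} with $t_0=t$. In the developed charts of $\beta$ and of $\beta^\eps$, the vertex is at $(t,0)$. Moving the origin there multiplies Fourier transforms by $e^{it\lambda\cos\phi}$. Lemma~\ref{l:cone} therefore gives
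\begin{align*}
\big(\Theta(\{\theta_0\})G^-\big)(\lambda,\theta_0+\phi)&=e^{-it\lambda(1-\cos\phi)}\Psi_\beta(\lambda,\phi),\\
\big(\Theta(\{\theta_0+\eps\pi\})G^+\big)(\lambda,\theta_0+\eps\pi+\phi)&=e^{-it\lambda(1-\cos\phi)}\Psi_{\beta^\eps}(\lambda,\phi).
\end{align*}
These atoms belong to the escaping parts. By \eqref{e:geomscat} with $J=\{\theta_0\}$, the two right-hand sides have the same image under $\Pi_\eps$.

It remains to replace $\Pi_\eps$ by $P_\eps$. Since $P_\eps$ commutes with dilations, its expression in the variable $\phi$ does not depend on $\lambda$. Near $\phi=0$, both projections are pseudodifferential operators of order $0$ with the same principal symbol. On functions supported near $0$, they thus agree and are local, up to fixed compact operators. A compact operator $B$ satisfies $\|B1_{|\phi|<\eta}\|\to0$ as $\eta\to0$, so it annihilates vectors concentrated at $\phi=0$. We obtain $P_\eps e^{-it\sigma^2/2}(\psi_{\beta^\eps}-\psi_\beta)=0$, which is \eqref{e:model}.
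\end{proof}

\subsection{The model problem}
We now study the relations \eqref{e:model} for their own sake. Call a beam \emph{nonzero} if $\psi_\beta\ne0$. Since $Q_t^++Q_t^-=\Id$, a nonzero beam that ends at a vertex has a nonzero successor. Similarly, a nonzero beam that starts at a vertex has a nonzero predecessor.

\begin{proposition}\label{p:model}
Let $\psi_\beta\in(L^2(\R)\otimes K)^\U$ satisfy \eqref{e:model}, and assume that some beam is nonzero. Then on every compact time interval there is an admissible ray made of nonzero beams.
\end{proposition}

The compact and the escaping parts in \eqref{e:split} satisfy \eqref{e:model} separately, so we treat them one at a time. For the compact part we use a uniqueness statement.

\begin{lemma}\label{l:indep}
Let $t_1<\dots<t_m$ and fix a sign $\eps$. If $g_j\in\ran Q^\eps_{t_j}\subset L^2(\R)$ and $\sum_jg_j=0$, then all the $g_j$ vanish.
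\end{lemma}

\begin{proof}
By the symmetry $\sigma\mapsto-\sigma$ we may take $\eps=+$. Then $g_j=e^{it_j\sigma^2/2}F_j$, with $F_j$ in the Hardy space of the upper half-plane. The function $\sum_je^{it_j\sigma^2/2}F_j(\sigma)$ is holomorphic there and tends to $0$ in $L^2_{loc}$ at the boundary. It thus vanishes identically.

On the line $\sigma=x+i$, the $F_j$ are bounded and $|e^{it\sigma^2/2}|=e^{-tx}$. If $m\ge2$, it follows that $|F_1(x+i)|\le Ce^{-(t_2-t_1)x}$ for $x>0$. The logarithmic integral of the bounded holomorphic function $F_1(\cdot+i)$ diverges, so $F_1=0$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:model} for compact parts]
After pairing with a fixed vector of $K^\U$, we may assume that $\psi_\beta\in L^2(\R)$.

Let $\beta_0,\dots,\beta_m$ be consecutive successors, all taken with the same sign $\eps$, and let $t_j$ be the starting time of $\beta_j$. By \eqref{e:model}, $\psi_{\beta_j}-\psi_{\beta_{j-1}}\in\ran Q_{t_j}^{-\eps}$. If $\psi_{\beta_0}=\psi_{\beta_m}=0$, these differences add up to $0$, and they all vanish by Lemma~\ref{l:indep}. Hence:
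\begin{equation}\label{e:chain}
\text{along a chain of constant sign, no nonzero beam lies between two zero beams.}
\end{equation}

Let $[t_*,t^*]$ be the time interval, enlarged so that it meets a nonzero beam. Say that a nonzero beam \emph{has a past} if, for one sign $\eps$, the chain of its $\eps$-predecessors is nonzero up to and including the first beam that starts before $t_*$. Define \emph{having a future} in the same way, with successors and $t^*$. A beam with both a past and a future lies on an admissible ray of the required kind.

Suppose that there is no such beam. Following nonzero predecessors, we find a nonzero beam $\beta$ that starts before $t_*$, and therefore has a past. It has no future, so it ends at a time at most $t^*$. Let $\beta^\eps$ be a nonzero successor. Since $\beta$ has no future, the chain of its $\eps$-successors contains a zero beam, which comes after $\beta^\eps$. By \eqref{e:chain}, no beam in the chain of $\eps$-predecessors of $\beta^\eps$ is zero. So $\beta^\eps$ has a past.

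We repeat the argument with $\beta^\eps$. After finitely many steps we reach a nonzero beam with a past that ends after $t^*$. It also has a future, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:model} for escaping parts]
We first attach to $\mathcal N$ a direction in the phase space of the variable $\sigma$. For $z=(\sigma,\zeta)\in\R^2$, let $k_z$ be the normalized Gaussian coherent state centered at $z$. For $a\in C(S^1)$, define the anti-Wick operator
\[
T_a=\frac1{2\pi}\int_{\R^2}a(z/|z|)\,\langle\,\cdot\,,k_z\rangle\,k_z\,dz .
\]
We have $T_1=\Id$ and $T_a^*=T_{\bar a}$. Moreover $T_aT_{a'}-T_{aa'}$ is compact, since the symbols have vanishing oscillation at infinity \cite{BC87}. So $a\mapsto T_a\otimes\Id$ is a $*$-representation of $C(S^1)$ on $\mathcal N$. Let $M$ be its projection-valued measure.

Put $\ell_t(z)=\zeta-t\sigma$ and $N_t=\{z\in S^1:\ell_t(z)=0\}$. The sets $N_t$ are pairwise disjoint, and each consists of two antipodal points. In the state $k_z$, the operator $D_\sigma-t\sigma$ has a Gaussian distribution with mean $\ell_t(z)$ and a variance that does not depend on $z$. If $a$ has compact support in $\{\eps\ell_t>0\}$, then $\|Q_t^{-\eps}k_z\|\le Ce^{-c|z|^2}$ on the cone over $\supp a$, and $Q_t^{-\eps}T_a$ is of trace class. Therefore, on $\mathcal N$,
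\begin{equation}\label{e:classical}
Q_t^\eps M(A)=M(A)Q_t^\eps=M(A)\qquad\text{for every Borel set }A\subset\{\eps\ell_t>0\}.
\end{equation}
In particular $Q_t^\pm$ commutes with $M(A)$ whenever $A$ contains $N_t$ or is disjoint from it.

Fix a nonzero beam $\beta_0$. Let $\mathcal T$ be the countable set of the times at which the rays containing $\beta_0$ visit a vertex.

\smallskip
\emph{Case 1: $M(N_t)\psi_{\beta_0}=0$ for all $t\in\mathcal T$.} Each $z\notin\bigcup_{t\in\mathcal T}N_t$ defines a ray containing $\beta_0$: at a visit occurring at time $t$, choose the sign of $\ell_t(z)$. This ray is admissible, since $\ell_t(z)$ is affine in $t$. On a compact time interval meeting $\beta_0$, only finitely many sequences of signs occur. One of them is obtained for a Borel set $A$ of directions with $M(A)\psi_{\beta_0}\ne0$. By \eqref{e:model} and \eqref{e:classical}, $M(A)\psi_\beta$ is constant along the corresponding ray. All its beams are thus nonzero.

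\smallskip
\emph{Case 2: $M(N_{t_0})\psi_{\beta_0}\neq0$ for some $t_0$.} Replacing each $\psi_\beta$ by $M(N_{t_0})\psi_\beta$ preserves \eqref{e:model}. Write $N_{t_0}=\{z_+,z_-\}$, where $\ell_t(z_\pm)$ has the sign of $\pm(t-t_0)$, and put $M_\pm=M(\{z_\pm\})$. Then $\psi_\beta=M_+\psi_\beta+M_-\psi_\beta$. By \eqref{e:model} and \eqref{e:classical}:
\begin{itemize}
\item after time $t_0$, the vector $M_\eps\psi_\beta$ is constant along chains of sign $\eps$;
\item before time $t_0$, it is constant along chains of sign $-\eps$.
\end{itemize}
Follow a nonzero component of $\psi_{\beta_0}$ in this way. If we meet no vertex at time exactly $t_0$, we obtain the required ray. Otherwise, passing to a predecessor if necessary, we find a nonzero beam $\beta$ that ends at time $t_0$.

Assume that $M_+\psi_\beta\ne0$; the other case is symmetric. Then $\beta$ has a nonzero past with all signs equal to $-$. Every nonzero beam starting at $t_0$ has a nonzero future of constant sign. We record a ray by three symbols: its sign before $t_0$, at $t_0$, and after $t_0$. We obtain an admissible ray of nonzero beams in each of the following situations:
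\begin{itemize}
\item $\psi_{\beta^-}\ne0$, with signs $(-,-,\pm)$;
\item $M_+\psi_{\beta^+}\ne0$, with signs $(-,+,+)$;
\item $M_-\psi_\beta\ne0$ and $\psi_{\beta^+}\neq0$, with signs $(+,+,\pm)$.
\end{itemize}
Suppose that none of them occurs. From $\psi_{\beta^-}=0$ and \eqref{e:model} we get $\psi_\beta=Q_{t_0}^+\psi_{\beta^+}$, so $\psi_{\beta^+}\ne0$. Then $\psi_\beta\in\ran M_+$ and $\psi_{\beta^+}\in\ran M_-$, so these vectors are orthogonal. Hence
\[
\|\psi_\beta\|^2=\langle Q_{t_0}^+\psi_{\beta^+},\psi_{\beta^+}\rangle=\langle\psi_\beta,\psi_{\beta^+}\rangle=0,
\]
a contradiction.
\end{proof}

\subsection{Existence of an unobserved ray}
\begin{proof}[Proof of Theorem~\ref{t:prop}]
Choose $\delta\in(0,r_0/2)$ with $T-4\delta\ge T'$. Call a curve $\gamma$ \emph{silent} if $\dot\gamma(t)\notin\Oc$ at all times $t\in(\delta,T-\delta)$ at which it is defined and not at a vertex. We look for a silent admissible ray on $[2\delta,T-2\delta]$.

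Let $\gamma$ be a regular geodesic such that $\dot\gamma(t_1+s)\in\supp\mu_{t_1}$ for some $t_1$ and some $|s|\le\delta$. Then $\gamma$ is silent. Indeed, Lemma~\ref{l:flat} gives $\dot\gamma(t+s)\in\supp\mu_t$ whenever the left-hand side is defined. So $\dot\gamma(t+s)\notin\Oc$ for almost every such $t\in(0,T)$, and then for all of them because $\Oc$ is open. In particular, every beam with $\psi_\beta\ne0$ is silent.

By Lemma~\ref{l:leave}, $\mu_{t_1}\ne0$ for some $t_1$. If $\supp\mu_{t_1}$ contains a vector whose geodesic is regular for all times, we are done. Otherwise, countable additivity and Lemma~\ref{l:flat} provide a vertex $p$ and a time $t_0$ for which $G^-$ or $G^+$ is nonzero. By \eqref{e:scat}, both are nonzero.

Let $\Sigma^\pm\subset\Ss$ be the support of $G^\pm$ for $\Theta$. Let $\gamma^-_\theta$ be the regular geodesic that reaches $p$ at time $t_0$ along the half-line of angle $\theta$, and $\gamma^+_\theta$ the one that leaves $p$ at time $t_0$ along it. By Lemma~\ref{l:cone} and the previous observation,
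\begin{equation}\label{e:silent}
\gamma^\pm_\theta\ \text{ is silent for every }\theta\in\Sigma^\pm .
\end{equation}
Let $\mathcal D_0$ be the set of angles for which these geodesics meet a vertex again, and put $\mathcal D=\mathcal D_0+\{0,\pi,-\pi\}$. This set is countable by Lemma~\ref{l:geom}. By \eqref{e:silent}, we are done if
\begin{equation}\label{e:done}
\text{there are }\theta\in\Sigma^-\setminus\mathcal D\text{ and a sign }\eps\text{ with }\theta+\eps\pi\in\Sigma^+ .
\end{equation}
Since $G^-\ne0$, at least one of the following three cases occurs.

\smallskip
\emph{Case 1: $\Theta(\{\theta\})G^-\ne0$ for some $\theta$.} Then the beam $\gamma_\theta^-$ is nonzero. Lemma~\ref{l:relation} and Proposition~\ref{p:model} give a silent admissible ray.

\smallskip
\emph{Case 2: $\Theta(\Ss\setminus\mathcal D)G^-_\infty\ne0$.} Choose $\eps$ such that $\Theta(\Ss\setminus\mathcal D)\Pi_\eps G^-_\infty\ne0$, and a point $\theta\notin\mathcal D$ in the support of $\Pi_\eps G^-_\infty$. Then \eqref{e:geomscat} gives \eqref{e:done}.

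\smallskip
\emph{Case 3: $G^-_0\ne0$.} Pairing with a vector of $K^\U$, we get a nonzero function $F\in L^2(\Ss)$ with $\supp F\subset\Sigma^-$ and $\supp\mathsf SF\subset\Sigma^+$. These two supports are nonempty, and each of their points is a limit of points of the same support outside $\mathcal D$. If $\supp\mathsf SF=\Ss$, then \eqref{e:done} holds.

Otherwise, let $\theta_0\in\supp\mathsf SF$ be an endpoint of an open arc on which $\mathsf SF=0$. We claim that
\begin{equation}\label{e:both}
\theta_0-\pi\in\supp F\qquad\text{and}\qquad\theta_0+\pi\in\supp F .
\end{equation}
Suppose that $F=0$ near $\theta_0-\eps\pi$. Then $\Pi_\eps F=-\Pi_{-\eps}F$ there, and \eqref{e:S} gives
\[
\mathsf SF=(\tau_{-\eps\pi}-\tau_{\eps\pi})\Pi_{-\eps}F\qquad\text{near }\theta_0 .
\]
The right-hand side is an $L^2$ function with one-sided spectrum which vanishes on an arc. It is identically zero by the F.~and M.~Riesz theorem. This contradicts $\theta_0\in\supp\mathsf SF$ and proves \eqref{e:both}.

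Now approach $\theta_0$ from one side by points of $\Sigma^+\setminus\mathcal D$. By \eqref{e:silent} and Lemma~\ref{l:geom}, the corresponding geodesics converge to a silent ray leaving $p$ at angle $\theta_0$, all of whose later signs equal some $\eps$. By \eqref{e:both}, $\theta_0-\eps\pi\in\supp F$. In the same way we get a silent ray arriving at $p$ at angle $\theta_0-\eps\pi$, all of whose earlier signs are equal. The concatenation of these two rays has sign $\eps$ at $p$. It is admissible and silent.
\end{proof}

\section{The full observability estimate}\label{s:full}

\subsection{Internal observation}\label{s:int}
Extend $b$ to an even function on $X$. Regular billiard trajectories lift to regular geodesics of $X$. By Lemma~\ref{l:geom}, the infimum \eqref{e:K} is also the minimum over admissible rays of length $T$. Moreover $\K$ is Lipschitz continuous in $T$.

\begin{proof}[Proof of Theorem~\ref{t:int}]
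\emph{Necessity.} Let $\gamma$ be a regular geodesic starting in the interior of $\Omega$. Let $f_n$ be a normalized wave packet concentrating at $\dot\gamma(0)$. Lemma~\ref{l:flat} holds for every ultrafilter, so $\|bU(t)f_n\|\to|b(\gamma(t))|$ for each $t\in[0,T]$. Apply \eqref{e:obs} to
\begin{equation}\label{e:packet}
v_n=U(t)f_n\mp(U(t)f_n)\circ\iota ,
\end{equation}
with the sign that matches the boundary condition. Dominated convergence gives $\K(T)\ge c/\mathfrak C_{obs}$ for an absolute constant $c>0$.

\smallskip
\emph{Sufficiency, narrow frequency bands.} It is enough to prove \eqref{e:obs} on $X$. Choose $T_0<T_1<T_2<T$ with $\K(T_0)>0$. We claim that there is $c>0$ such that
\begin{equation}\label{e:band}
\int_0^{T_1}\|bU(t)f\|^2dt\ge c\|f\|^2\qquad\text{if }\lambda\ge1/c\text{ and }f=1_{[\lambda,(1+c)\lambda]}(\Lambda)f .
\end{equation}
If not, there is a normalized sequence $f_n$, with spectrum in $[\lambda_n,(1+1/n)\lambda_n]$ and $\lambda_n\to\infty$, for which the integral tends to $0$. After extraction, $\|bU(t)f_n\|\to0$ for almost every $t\in(0,T_1)$. With $h_n=1/\lambda_n$, this sequence defines a nonzero vector of $\Hc(X)$. Apply Theorem~\ref{t:prop} to the set $\Oc$ of unit vectors based in $\{b\ne0\}$. It gives an admissible ray of length $T_0$ along which $b=0$. This contradicts $\K(T_0)>0$.

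By complex conjugation, \eqref{e:band} also holds for $U(-t)$.

\smallskip
\emph{Summation over the bands.} We argue as in \cite{Leb92}. Choose $\chi\in C_c^\infty(0,T_2)$ equal to $1$ on an interval of length $T_1$. Choose smooth functions $\phi_k$ with $\sum_k\phi_k^2\le1$ everywhere and $\sum_k\phi_k^2=1$ outside a compact set. We take them to be dilates and reflections of a single function, supported in intervals $\pm[\lambda_k,(1+c)\lambda_k]$, with $\lambda_k$ growing geometrically.

Let $v$ solve \eqref{e:wave}. For large $k$, \eqref{e:band} applies to the solution $\phi_k(D_t)v$. The commutator $[\chi,\phi_k(D_t)]$ has kernel $(\chi(t)-\chi(s))\check\phi_k(t-s)$, and $\|v(t)\|\le C(1+|t|)\E_0(v)^{1/2}$. Therefore
\[
\E_0(\phi_k(D_t)v)\le C\|\chi\,\phi_k(D_t)bv\|_{L^2(\R\times X)}^2\le C\|\phi_k(D_t)\chi bv\|_{L^2(\R\times X)}^2+C\lambda_k^{-2}\E_0(v).
\]
Sum over $k\ge k_0$, with $k_0$ large enough to absorb the last term. We obtain
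\begin{equation}\label{e:relaxed}
\E_0(v)\le C\int_0^{T_2}\|bv(t)\|^2dt+C\,\E_0(\mathsf Pv),
\end{equation}
where $\mathsf P$ is a spectral projection of $\Delta$ of finite rank.

\smallskip
\emph{Low frequencies.} For $\tau\in[T_2,T]$, let $\mathcal I_\tau$ be the space of solutions with $bv=0$ on $(0,\tau)$. By \eqref{e:relaxed}, these spaces have finite dimension. They are nonincreasing in $\tau$, hence constant on some interval, and their common value there is invariant under time translations. If it is not zero, it contains a solution $e^{i\lambda t}e(x)$, where $e$ is an eigenfunction with $be=0$. But $e$ is analytic on the connected set $X_0$ and $b\not\equiv0$, so $e=0$. Thus $\mathcal I_T=\{0\}$.

Finally, if \eqref{e:obs} failed, a normalized sequence violating it would have a weak limit in $\mathcal I_T$. This limit would be nonzero by \eqref{e:relaxed}, which is impossible.
\end{proof}

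\subsection{Boundary observation}
Let $\Gamma=\{b\ne0\}$. Near a point of $\overline\Gamma$, we use a flat chart of $X$ in which $\Omega=\{x_2>0\}$. We need two classical facts. The first is the Rellich estimate \cite{Lio88}. For a bounded time interval $J$ and a neighborhood $W$ of $\supp b$, Dirichlet solutions satisfy
\begin{equation}\label{e:rellich}
\int_J\|b\,\dd_\nu v\|^2dt\le C\sup_{t\in J}\int_W\big(|\dd_tv|^2+|\nabla v|^2\big).
\end{equation}
It is local and does not involve the vertices. The second is Plancherel's formula. If $w=e^{-it|D|}g$ and $\hat g$ is supported in $\{\xi_2>0\}$, then
\begin{equation}\label{e:planch}
\iint_{x_2=0}|w|^2\,dx_1dt=\int\frac{|\xi|}{\xi_2}|\hat g|^2d\xi,\qquad
\iint_{x_2=0}|\dd_2w|^2\,dx_1dt=\int|\xi|\,\xi_2\,|\hat g|^2d\xi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:bdry}]
\emph{Necessity.} Take the odd solutions \eqref{e:packet} along a regular trajectory $\gamma$. Near each reflection, $v_n$ is twice the odd part of a plane wave packet, up to an error of energy $o(h^{-2})$. Away from the reflections, its energy near $\supp b$ is $o(h^{-2})$. By \eqref{e:rellich} and \eqref{e:planch},
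\[
\limsup_n\, h^2\int_0^T\|b\,\dd_\nu v_n\|^2dt\le4\sum_tb^2(\gamma(t))\cos\vartheta(t).
\]
Since $h^2\E_1(v_n)$ is bounded from below, \eqref{e:obsb} gives $\K_\dd(T)>0$.

\smallskip
\emph{Sufficiency.} On a regular trajectory, reflections on $\supp b$ are separated by a fixed positive time. So if $\K_\dd(T_0)>0$, every regular trajectory of length $T_0$ has a reflection at which $b^2\cos\vartheta\ge c_0$, for a fixed $c_0>0$. By Lemma~\ref{l:geom}, every admissible ray of length $T_0$ crosses $\Gamma$ transversally.

Fix $T_1\in(T_0,T)$. We prove \eqref{e:band} for odd $f$, with $\lambda^{-1}b\,\dd_\nu U(t)f$ in place of $bU(t)f$. If it fails, we get an odd nonzero $f\in\Hc(X)$ such that $u_n=U(t)f_n$ satisfies $hb\,\dd_\nu u_n\to0$ in $L^2((0,T_1)\times\dd\Omega)$.

Let $t_0\in(0,T_1)$, and let $\rho$ be a unit vector at a point of $\Gamma$ that points into $\Omega$. Consider
\[
w_n=\chi e^{-i(t-t_0)|D|}\Op_h(a)g_n,
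\]
where $g\in\Hc(\R^2)$ is arbitrary, $a$ is supported very close to $\rho$, and $\chi$ is a cutoff to the chart. For a small fixed $\tau$, the function $w_n$ is negligible in $\{x_2>0\}$ at time $t_0-\tau$, and negligible in $\{x_2<0\}$ at time $t_0+\tau$. Apply Green's formula on $(t_0-\tau,t_0+\tau)\times\{x_2>0\}$. Since $u_n=0$ on the boundary, it gives
\[
2\,|\langle u_n,w_n\rangle(t_0+\tau)|\le\int_{t_0-\tau}^{t_0+\tau}\!\!\int_{x_2=0}|h\dd_2u_n|\,|w_n|\,dx_1dt+o(1).
\]
The right-hand side tends to $0$ by \eqref{e:planch}. As $g$ is arbitrary, Lemma~\ref{l:flat} shows that $\rho\notin\supp\mu_{t_0}$. Since $u$ is odd, the same holds for vectors pointing out of $\Omega$.

Let $\Oc$ be the open set of vectors whose regular geodesic crosses $\Gamma$ transversally at a time in $(-\eta,\eta)$, where $2\eta<T_1-T_0$. By Lemma~\ref{l:flat}, $\mu_t(\Oc)=0$ for $t\in(\eta,T_1-\eta)$. Theorem~\ref{t:prop} gives an admissible ray of length $T_0$ that never crosses $\Gamma$ transversally, a contradiction.

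The last two steps of Section~\ref{s:int} now apply with $\E_1$ in place of $\E_0$. The commutators are bounded by means of \eqref{e:rellich}. An odd eigenfunction with $\dd_\nu e=0$ on $\Gamma$ is analytic across $\Gamma$ and has zero Cauchy data there, so it vanishes.
\end{proof}

\subsection{The resolvent estimate}
\begin{proof}[Proof of Corollary~\ref{c:res}]
Let $B(0,R)$ contain the obstacle and $\supp\chi$. Let $\Omega$ be the exterior of the obstacle in a square containing $\overline{B(0,R+4)}$. Take $b$ continuous, with $b=0$ on $B(0,R+1)$ and $b=1$ outside $B(0,R+2)$. The nontrapping condition gives $\K(T)>0$ for some $T$.

For $w\in D(\Delta)$ we have
\[
\|U(t)w-e^{-it\lambda}w\|\le|t|\,\|(\Lambda-\lambda)w\|\le|t|\lambda^{-1}\|(\Delta+\lambda^2)w\| .
\]
Theorem~\ref{t:int}, applied to $U(t)w$, therefore gives $\|w\|\le C\lambda^{-1}\|(\Delta+\lambda^2)w\|+C\|bw\|$.

Let $u$ be the outgoing solution of $(\Delta+\lambda^2)u=F$, with $\supp F\subset B(0,R)$. Take $w=\kappa u$, where $\kappa$ is a cutoff equal to $1$ on $B(0,R+2)$ and supported in $B(0,R+3)$. Then
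\begin{equation}\label{e:hautus}
\|w\|\le C\lambda^{-1}\|F\|+CN,\qquad N^2=\int_{R+1<|x|<R+3}\big(|u|^2+\lambda^{-2}|\nabla u|^2\big).
\end{equation}
For $r>R$, write $u=\sum_kc_kH^{(1)}_k(\lambda r)e^{ik\theta}$. Green's formula gives $4\sum_k|c_k|^2\le\|F\|\,\|w\|$.

We use Debye's asymptotics on $R+1<r<R+3$. If $|k|\le\lambda(R+\frac12)$, then $H_k^{(1)}$ and its derivative are $O(\lambda^{-1/2})$ at $\lambda r$. For larger $|k|$, they are smaller by a factor $Ce^{-c|k|}$ than the values of $|H_k^{(1)}(\lambda r')|$ for $R<r'<R+\frac14$. Hence
\[
N^2\le C\lambda^{-1}\|F\|\,\|w\|+Ce^{-c\lambda}\|w\|^2 .
\]
Together with \eqref{e:hautus}, this gives $\|w\|\le C\lambda^{-1}\|F\|$ for large $\lambda$.
\end{proof}

\appendix
\section{Geometric facts}\label{s:geom}

\begin{lemma}\label{l:geom}
\begin{enumerate}
\item On a compact time interval, the uniform limits of regular geodesics are exactly the admissible rays. Away from the visits to vertices, the velocities converge as well.
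\item Fix $x\in X$, a direction $\theta_0$ at $x$, and $L>0$. Let $\theta$ tend to $\theta_0$ from one side. The geodesics issued from $x$ in the direction $\theta$ are eventually regular on $(0,L]$. They converge to a ray whose signs on $(0,L)$ are all equal, and this sign depends only on the side. In particular, only countably many directions at $x$ lead to a vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be a ray on a compact interval, with visits at the times $t_j$ and signs $\eps_j$. We extend it slightly if an endpoint is a vertex. Consider a thin strip around the corresponding segment of the $x_1$-axis, and remove the slits
\[
\{x_1=t_j,\ \eps_jx_2\ge0\}.
\]
The map $(t,0)\mapsto\gamma(t)$ extends to an orientation-preserving local isometry from the slit strip to $X_0$. Indeed, passing below $(t_j,0)$ increases the polar angle by $\pi$, and passing above decreases it by $\pi$.

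If $\gamma$ is admissible, there is an affine function $\ell$ with $\eps_j\ell(t_j)>0$ for all $j$. For small $\eta>0$ the line $x_2=-\eta\ell(x_1)$ avoids the slits. Its image is a regular geodesic, which tends to $\gamma$ as $\eta\to0$.

Conversely, consider a uniformly convergent sequence of regular geodesics. Near a vertex they are straight lines in the developed cone, and after extraction they all pass on the same side at each visit. So the limit is a ray, with the corresponding signs. The geodesics develop into straight lines of its slit strip, and a straight line changes side of the axis at most once. This proves (1).

For (2), apply the construction to the two rays issued from $x$ in the direction $\theta_0$ whose signs are constant, with $\ell(x_1)=\pm x_1$. It shows that a punctured neighborhood of $\theta_0$ contains no direction leading to a vertex within time $L$. By compactness, there are finitely many such directions for each $L$.
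\end{proof}

\end{document}
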